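\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Hel}{Hel}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[A product theorem with $n^{2+\epsilon}$ factors]{Growth in permutation groups: a product theorem with $n^{2+\epsilon}$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Helfgott's product theorem for $\Alt(n)$ and $\Sym(n)$ concerns products of $n^C$ factors, with $C$ a large constant. We show that the correct exponent is $2$. If $A$ is a symmetric generating set containing the identity and $n$ is large, then $A^{n^{2+\epsilon}}$ either is the whole group or has at least $|A|^{1+\delta}$ elements. We can take $\delta=(\log n)^{-6}$ for every $A$, and $\delta$ depending only on $\epsilon$ once $|A|\geq \exp(n^\epsilon)$. Both statements fail for $n^{2-\epsilon}$ factors. The proof does not use the classification of finite simple groups.
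\end{abstract}
\maketitle

\section{Introduction}

A product theorem says that a generating set $A$ of a group $G$ grows under multiplication unless it is about to fill $G$:
\begin{equation}\label{eq:shape}
A^R=G\qquad\text{or}\qquad |A^R|\geq |A|^{1+\delta}.
\end{equation}
For $\SL_2(\mathbb{Z}/p\mathbb{Z})$ \cite{Hel08}, and for simple groups of Lie type of bounded rank \cite{BGT}, \cite{PS}, this holds with $R$ and $\delta$ constant. For $\Alt(n)$ and $\Sym(n)$ it does not. The following substitute was obtained by reworking the quasipolynomial diameter bound of Helfgott and Seress \cite{HS}.

\begin{thm}[{Helfgott \cite[Thm.~1.4]{Hel18}}]\label{thm:helf}
There are $C,c>0$ with the following property. Let $e\in A=A^{-1}\subset\Sym(n)$, with $\langle A\rangle$ $3$-transitive and $|A|\geq n^{C(\log n)^2}$. Then either
\[|A^{n^C}|\geq |A|^{1+c\frac{\log\log|A|}{(\log n)^2\log\log n}},\]
or the diameter of $\langle A\rangle$ with respect to $A$ is at most $n^C$ times the worst-case diameter of a transitive group of degree $\leq n$ which has degree $\leq e^{-1/10}n$ or is neither alternating nor symmetric.
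\end{thm}

The proof uses about $n^{10}$ factors. Buci\'c, He and Ku\v{c}er\'ak \cite{BHK} have since proved that $\Alt(n)$ has diameter at most $n^C$ for some absolute $C$; we know their theorem through the statement in \cite[Thm.~A.17]{XR}. Thus (\ref{eq:shape}) holds for some polynomial $R$, and the remaining question is how many factors are needed. We determine the exponent.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there are $\delta>0$ and $n_0$ such that the following holds. Let $n\geq n_0$ and $R=\lfloor n^{2+\epsilon}\rfloor$. Let $e\in A=A^{-1}\subset\Sym(n)$, with $\langle A\rangle$ $2$-transitive. Then either $A^R=\langle A\rangle$, or
\[
|A^R|\geq\begin{cases}|A|^{1+\delta}&\text{if $|A|\geq\exp(n^\epsilon)$},\\
|A|^{1+(\log n)^{-6}}&\text{otherwise.}\end{cases}
\]
\end{thm}

There is no lower bound on $|A|$, and no alternative involving a second group. For $|A|\geq\exp(n^\epsilon)$ the growth is by a fixed power, as in bounded rank. The exponent $2$ cannot be lowered, even for sets much smaller than the group.

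\begin{prop}\label{prop:sharp}
Let $0<\epsilon<1$. For infinitely many $n$, there is a generating set $e\in A=A^{-1}$ of $\Sym(n)$ with $e^n\leq|A|\leq (n!)^{\epsilon/2}$ and
\[|A^{n^{2-\epsilon}}|\leq |A|^{1+n^{-\epsilon/5}}.\]
\end{prop}

It is conjectured that $2$ is also the right exponent for the diameter (see \cite[\S1]{EMST}). Keevash and Lifshitz \cite{KL} gave essentially optimal diameter bounds for generating sets of density $2^{-O(n)}$. Theorem \ref{thm:main} gives the exponent $2+\epsilon$ down to density $2^{-c_\epsilon n\log n}$.

\begin{cor}
In Theorem \ref{thm:main}, we may choose $\delta$ so that $|A|\geq(n!)^{1-\delta/2}$ implies $A^R=\langle A\rangle$.
\end{cor}
\begin{proof}
For $\delta<1$, the other alternative would give $|A^R|>n!$.
\end{proof}

{\em Overall idea.} Suppose $A^R$ is not much larger than $A$. Then a subgroup containing many elements of $A^R$ contains many elements of $A^2$. We use long words only to locate such subgroups, and then return to $A^2$. In this way the costs of the different steps are never multiplied together.

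The first step (\S\ref{sec:mix}) produces a random word of length at most $R$ that is almost uniform on pairs of points. A random walk can need $n^4$ steps for this. The Varopoulos--Carne inequality lets us shorten the walk, and the lack of growth completes the mixing. The second step (\S\ref{sec:wiel}) finds many short elements supported on one small set. The last step (\S\ref{sec:main}) turns them into $3$-cycles.

The route through a stabilizer chain, an alternating section and an element of small support is that of \cite{HS} and \cite{Hel18}. It goes back to work of Babai \cite{Bab} and Pyber \cite{Pyb} on $2$-transitive groups. In \cite{Hel18}, the element of small support comes from a lemma of Wielandt on subgroups, and reaching it forces a descent to another group. We prove a version of that lemma for slowly growing sets.

{\em Further perspectives.} We do not prove that the diameter is $n^{2+o(1)}$, and iterating Theorem \ref{thm:main} does not recover \cite{BHK}. Nor do we obtain a constant $\delta$ when $|A|=\exp(n^{o(1)})$. In that range our growth exponent is smaller than the one in Theorem \ref{thm:helf} by a power of $\log n$; the gain is in the number of factors and in the removal of the descent.

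{\em Notation.} Groups act on the right on a set $\Omega$ of size $n$, and cosets are right cosets. We write $K^g=g^{-1}Kg$. The stabilizer of a point $z$ is $K_z$, and the pointwise stabilizer of a set $U$ is $K_{(U)}$; we use the same notation for subsets of groups. For real $\rho\geq0$, $A^\rho$ means $A^{\lfloor\rho\rfloor}$. The {\em length} of $g$ is the least $j$ with $g\in A^j$. Logarithms are natural, $\Ent$ is Shannon entropy and $\KL$ is relative entropy. Implied constants depend only on $\epsilon$, and $n$ is large in terms of $\epsilon$.

\section{Toolbox}

\subsection{The standing hypothesis}
We may assume $\epsilon\leq1/10$. Put
\[h=\log|A|\leq n\log n,\qquad\alpha=\epsilon/10,\qquad\eta=\epsilon/100.\]
In the {\em large case}, $h\geq n^\alpha$, we let $\delta$ be a constant that is sufficiently small in terms of $\epsilon$. It is chosen after all other constants, and implied constants do not depend on it. In the {\em small case}, $h<n^\alpha$, we let $\delta=(\log n)^{-6}$. Put $\kappa=\delta h$. Until the end of \S\ref{sec:main}, we assume that $A$ is as in Theorem \ref{thm:main} and that
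\begin{equation}\label{eq:H}
|A^R|\leq e^\kappa|A|,\qquad h\geq(\log n)^7.
\end{equation}
In particular $\kappa\geq\log n$. We shall deduce that $A^R=\langle A\rangle$.

This proves the theorem. Indeed, suppose that the first inequality holds and $A^R\neq\langle A\rangle$. Taking every third vertex of a geodesic from $e$, we find $\lfloor R/3\rfloor$ disjoint translates of $A$ in $A^R$. Hence $\kappa\geq\log n$, and the second inequality holds in both cases.

\subsection{Subgroups and cosets}
For $K\leq\Sym(\Omega)$, define
\[f(K)=\log\max_g|A\cap Kg|.\]
Choose $a\in A$ such that $Ka$ attains the maximum, and put $A_K=(A\cap Ka)a^{-1}$. Thus $A_K\subset A^2\cap K$ and $|A_K|=e^{f(K)}$. The next lemma is a form of the orbit--stabilizer estimates in \cite[\S2.2]{Hel18}.

\begin{lem}\label{lem:cos}
\begin{enumerate}
\item[(a)] If $K'\leq K$, then $A_K$ meets at least $e^{f(K)-f(K')}$ cosets of $K'$.
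\item[(b)] Let $K_0\geq\dots\geq K_j$. Suppose that $A^{\rho_i}\cap K_{i-1}$ meets $N_i$ cosets of $K_i$, and that $\sum\rho_i\leq R-3$. Then $\sum\log N_i\leq f(K_0)-f(K_j)+\kappa$. In particular, $|A^{R-3}\cap K|\leq e^{f(K)+\kappa}$ for every $K$.
\item[(c)] If $g\in A^{R/10}$, then $f(K^g)\geq f(K)-\kappa$.
\item[(d)] If $K_1,K_2\leq K$, then $f(K_1)-f(K_1\cap K_2)\leq f(K)-f(K_2)+\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
A coset of $K'$ contains at most $e^{f(K')}$ elements of $A_K$, which gives (a). For (b), consider the products $b\,g_j\cdots g_1a$. Here $b\in A_{K_j}$, the element $g_i$ runs over representatives of the $N_i$ cosets, and $a\in A$ runs over representatives of at least $e^{h-f(K_0)}$ cosets of $K_0$. These products are distinct elements of $A^R$. For (c), apply the last statement of (b) to $K^g\supset A_K^g$. For (d), bound the number of cosets of $K_2$ met by $A_{K_1}$ from below by (a) and from above by (b).
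\end{proof}

\begin{lem}\label{lem:col}
Let $A'\subset A$ with $|A'|\geq|A|/2$. Let $U\subset\Omega$ and $c\in A^{R/10}$. We can colour $A$ with at most $2e^\kappa n^{|U|}$ colours so that, whenever $a$ and $a'$ have the same colour, $c^{-1}a^{-1}a'c$ fixes $U$ pointwise and is a product of four elements of $A'\cup A'^{-1}$.
\end{lem}
\begin{proof}
We use Ruzsa's covering argument. Take a maximal $Z\subset Ac$ for which the sets $zA'$, $z\in Z$, are disjoint. Then $|Z|\leq2e^\kappa$, and every $ac$ equals $zu$ for some $z\in Z$ and $u\in A'A'^{-1}$. Colour $a$ by $z$ and the restriction of $u^{-1}$ to $U$.
\end{proof}

\begin{lem}\label{lem:gen}
Let $B=B^{-1}\subset A^\rho$, where $3h\rho\leq R$. Then $\langle B\rangle$ is generated by a symmetric set $S\subset B$ with $|S|\leq6h$.
\end{lem}
\begin{proof}
Choose $g_1,g_2,\dots\in B$, each outside the group generated by its predecessors. The $2^j$ subproducts of $g_1\cdots g_j$ are distinct. Since $|A^R|\leq e^{2h}$, we must stop before $j=\lfloor3h\rfloor$.
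\end{proof}

\subsection{Graphs and random walks}
\begin{lem}\label{lem:heat}
Let $P$ be a symmetric stochastic $N\times N$ matrix with diagonal entries $\geq1/2$. Suppose that the pairs with $P(x,y)\geq1/D$ form a connected graph. Then $|P^t(x,y)-1/N|\leq4\sqrt{D/t}$ for all $x$, $y$ and $t\geq1$.
\end{lem}
\begin{proof}
This is the usual Nash argument. Let $v=P^t(x,\cdot)-1/N$ and $b=\max|v|$. The eigenvalues $\lambda$ of $P$ lie in $[0,1]$, and $\lambda^t(1-\lambda)\leq1/t$. Hence
\[\sum_{\{y,y'\}}P(y,y')(v(y)-v(y'))^2=\langle v,(I-P)v\rangle\leq v(x)/t\leq b/t.\]
Change the sign of $v$, if necessary, so that it takes the value $b$. Take a shortest path in the graph from a point where $v=b$ to a point where $v\leq b/2$. As $\sum|v|\leq2$, it has at most $4/b$ edges. By Cauchy--Schwarz, the sum on the left is at least $b^3/(16D)$.
\end{proof}

For probability measures $\nu,\nu'$ on a finite set, let $\Hel(\nu,\nu')=\sum(\sqrt\nu-\sqrt{\nu'})^2$. This function is jointly convex, and is at most $\KL(\nu\|\nu')$. We write $\nu^s$ for the image of $\nu$ under a permutation $s$.

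\begin{lem}\label{lem:hel}
Let $\mu$ be a probability measure on the permutations of an $N$-element set, with $\mu(e)\geq1/2$. Let $\nu$ be the distribution of the $\mu$-walk, started at a given point and stopped at a uniformly random time in $\{0,\dots,t-1\}$. Then $\sum_s\mu(s)\Hel(\nu^s,\nu)\leq6(\log N)/t$.
\end{lem}
\begin{proof}
Let $\nu_j$ be the distribution at time $j$. Then
\[I_j:=\Ent(\nu_{j+1})-\Ent(\nu_j)=\sum_s\mu(s)\KL(\nu_j^s\|\nu_{j+1})\geq\sum_s\mu(s)\Hel(\nu_j^s,\nu_{j+1}).\]
In particular $\Hel(\nu_j,\nu_{j+1})\leq2I_j$. The triangle inequality for $\sqrt{\Hel}$ now gives $\sum_s\mu(s)\Hel(\nu_j^s,\nu_j)\leq6I_j$. Since $\sum I_j\leq\log N$, the claim follows by convexity.
\end{proof}

\subsection{Classical facts}
We use the following results. The first two are elementary.
\begin{enumerate}
\item[(F1)] A connected graph on $N$ vertices, in which every ball of radius $1$ has at least $d$ vertices, has diameter at most $3N/d$.
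\item[(F2)] If the supports of two permutations share $j$ points, their commutator moves at most $3j$ points. If $j=1$, it is a $3$-cycle.
\item[(F3)] A primitive group containing a $3$-cycle contains the alternating group \cite[Thm.~3.3A]{DM}.
\item[(F4)] Let $\Sigma$ be a direct product of alternating groups of degrees $\geq w\geq6$. Every element of $\Sigma$ is a commutator \cite{Mil}. If $\Theta\subset\Sigma$ has density $>(w-1)^{-1/3}$, then $\Theta^3=\Sigma$ (\cite{Gow}, \cite[Cor.~1]{NP}).
\item[(F5)] Let $|V|\geq(\log n)^2$, with $n$ large. A subgroup of $\Alt(V)$ of index $\leq n$ preserves a set $J$ with $|J|\leq\log n$ and contains $\Alt(V\setminus J)$. This is a special case of \cite[Thm.~5.2A]{DM}.
\item[(F6)] (Varopoulos--Carne \cite{Car}.) A symmetric random walk from $e$ with steps in $A$ is, at time $j$, at a given element of length $\rho$ with probability at most $2e^{-\rho^2/2j}$.
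\end{enumerate}

\section{Mixing on pairs with short words}\label{sec:mix}

Let $\Omega^{(2)}$ be the set of the $N=n(n-1)$ ordered pairs of distinct points.

\begin{prop}\label{prop:mix}
There is a random element $c$ of $A^{R/10}$ such that $|\Prob(p^c=p')-1/N|\leq n^{-8}$ for all $p,p'\in\Omega^{(2)}$.
\end{prop}

The proof takes up this section.

\subsection{The walk}
Put $M=n^{\epsilon/5}$ and $t=\lceil n^4M^2/h\rceil$. Let $S\subset A$ be the generating set given by Lemma \ref{lem:gen}. Let $\mu$ put mass $1/2$ at $e$, mass $1/4$ uniformly on $S$, and mass $1/4$ uniformly on $A$. Let $Y$ be the position of the $\mu$-walk at a uniformly random time in $\{t,\dots,2t-1\}$. Write $\nu_p$ for the distribution of $p^Y$.

If $Y$ has length greater than $\rho=\lceil5n^2M\rceil$, then the walk has visited one of the at most $e^{2h}$ elements of length exactly $\rho$. By (F6),
\begin{equation}\label{eq:short}
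\Prob(Y\notin A^\rho)\leq4t\,e^{2h}e^{-\rho^2/4t}\leq4te^{-h}\leq n^{-10}.
\end{equation}
It is therefore enough to show that every $\nu_p$ is within total variation distance $1/10$ of the uniform distribution. We can then let $c$ be a product of $\lceil10\log n\rceil$ independent copies of $Y$, replaced by $e$ if it is too long.

Lemma \ref{lem:heat}, with $D=24h$, gives $|\nu_p(p')-1/N|\leq20h/(n^2M)$. This suffices if $h\leq M/100$. Assume from now on that $h>M/100$, so that we are in the large case. All $t$-step transition probabilities on $\Omega^{(2)}$, and hence all values of $\nu_p$, are then at most $m/N$, where $m=120h/M$.

Define $\psi_p(x,z)=\sqrt{N\nu_p(x,z)}\in[0,\sqrt m]$, with $\psi_p(x,x)=0$. Norms are $L^2$-norms for the uniform probability measure. Lemma \ref{lem:heat}, applied to the walk on $\Omega$, shows that all rows and columns of $\psi_p$ have norm $1+o(1)$.

Each $\nu_p$ is a convex combination, with weights $\leq m/N$, of the $N$ distributions considered in Lemma \ref{lem:hel}. Hence
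\begin{equation}\label{eq:energy}
\begin{aligned}
\max_p\sum_s\mu(s)\Hel(\nu_p^s,\nu_p)&\leq6(\log N)/t,\\
\sum_s\mu(s)\max_p\Hel(\nu_p^s,\nu_p)&\leq6m(\log N)/t.
\end{aligned}
\end{equation}
We have $Nm(\log N)/t\ll(\log n)^3M^{-3}$. By the second inequality and Markov's inequality, there is a set $A'\subset A$ with $|A'|\geq|A|/2$ such that
\begin{equation}\label{eq:entry}
|\psi_p(x^a,z^a)-\psi_p(x,z)|\leq1/M\qquad\text{for all $a\in A'\cup A'^{-1}$ and all $p,x,z$.}
\end{equation}

\subsection{Twins}
Call $x,y\in\Omega$ {\em twins} if $\|\psi_p(x,\cdot)-\psi_p(y,\cdot)\|\leq M^{-1/4}$ for every $p$.

\begin{lem}\label{lem:twin}
For some $p_0\in\Omega^{(2)}$, the pairs of twins have $\nu_{p_0}$-measure at least $n^{-34\delta}$.
\end{lem}
\begin{proof}
If $x$ and $y$ are not twins, then for some $p$ the points $z$ with $|\psi_p(x,z)-\psi_p(y,z)|>4/M$ form a set of density at least $1/(2m\sqrt M)$. A random choice gives a set $U$ that meets one such set for each pair of non-twins, with
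\[|U|\ll m\sqrt M\log n\ll hM^{-1/2}\log n.\]
By (\ref{eq:entry}), a product of four elements of $A'\cup A'^{-1}$ that fixes $U$ pointwise sends every point to a twin. So, for each $c\in A^{R/10}$, Lemma \ref{lem:col} colours $A$ with at most $e^{2\kappa}$ colours in such a way that $x^{ac}$ and $x^{a'c}$ are twins for all $x$ whenever $a,a'$ have the same colour.

Identify $\Omega$ with $\{1,\dots,n\}$, and let $X$ be uniform on $A$. Let $\lambda_i$ be the conditional distribution of $i^X$ given $1^X,\dots,(i-1)^X$. Define a measure on $\Omega^{(2)}$ by
\[\omega(y,y')=\sum_i\mathbb{E}\,\lambda_i(y)\lambda_i(y').\]
It does not depend on $c$, and its total mass is at most $\sum_i\mathbb{E}\Ent(\lambda_i)=h$. We claim that, for each $c\in A^{R/10}$, the pairs that $c$ sends to twins have $\omega$-measure at least $hn^{-33\delta}$. Averaging over $c=Y$ and using (\ref{eq:short}) then proves the lemma.

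Fix $c$. Let $\lambda_i'$ be defined like $\lambda_i$, but conditioning on the colour of $X$ as well. By the chain rule,
\[\sum_i\mathbb{E}\Ent(\lambda_i')\geq h-2\kappa,\qquad\sum_i\mathbb{E}\KL(\lambda_i'\|\lambda_i)\leq2\kappa.\]
Consider an outcome $(\lambda,\lambda')$ of $(\lambda_i,\lambda_i')$. Let $Z$ be the support of $\lambda'$; any two points of $Z^c$ are twins. Let $y_0\in Z$ maximize $\lambda$ on $Z$, and put $u=\lambda'(Z\setminus\{y_0\})$. Then $\Ent(\lambda')\leq u\log(en/u)$.

Call the outcome {\em good} if $u\geq n^{-2}$ and $\KL(\lambda'\|\lambda)\leq4\delta\Ent(\lambda')$. The other outcomes contribute at most $h/2+o(1)$ to $\sum_i\mathbb{E}\Ent(\lambda_i')$, so the good ones contribute at least $h/3$. A good outcome has $\Ent(\lambda')\leq4u\log n$ and $\KL(\lambda'\|\lambda)\leq16\delta u\log n$. The log-sum inequality gives
\[\KL(\lambda'\|\lambda)\geq\log\frac1{\lambda(Z)},\qquad\KL(\lambda'\|\lambda)\geq u\log\frac{u}{e\,\lambda(Z\setminus\{y_0\})}.\]
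Therefore
\[\sum_{\substack{y,y'\in Z\\y\neq y'}}\lambda(y)\lambda(y')\geq\lambda(Z)\lambda(Z\setminus\{y_0\})\geq\frac ue\,n^{-32\delta}\geq\frac{n^{-32\delta}}{11\log n}\Ent(\lambda').\]
Summing over the good outcomes proves the claim.
\end{proof}

\subsection{An invariant partition}
Fix $p_1\in\Omega^{(2)}$. We shall show that $\nu_{p_1}$ is nearly uniform. Taking maxima over $p\in\{p_0,p_1\}$, put
\[d(x,y)=\max_p\|\psi_p(x,\cdot)-\psi_p(y,\cdot)\|,\qquad e_s(x)=\max_p\|\psi_p(x^s,(\cdot)^s)-\psi_p(x,\cdot)\|.\]
Then $d$ is a pseudometric, and $|d(x^s,y^s)-d(x,y)|\leq e_s(x)+e_s(y)$. By the first inequality in (\ref{eq:energy}),
\begin{equation}\label{eq:defect}
n\sum_{s\in S}\sum_xe_s(x)^2\ll\frac{n^2h\log n}{t}\ll\frac{(\log n)^3}{M^2}.
\end{equation}

Let $\chi$ be $1$ on $[0,1]$, $0$ on $[2,\infty)$, and linear in between. For $M^{-1/4}\leq\theta\leq1$, define
\[F_\theta(x)=\bigl\|\psi_{p_0}(x,\cdot)\,\chi(d(x,\cdot)/\theta)\bigr\|\leq2.\]
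We have
\[|F_\theta(x^s)-F_\theta(x)|\leq e_s(x)+\theta^{-1}\bigl\|\psi_{p_0}(x,\cdot)(e_s(x)+e_s(\cdot))\bigr\|.\]
Since the rows and columns of $\psi_{p_0}$ have bounded norm, it follows that $\sum_x|F_\theta(x^s)-F_\theta(x)|^2\ll\theta^{-2}\sum_xe_s(x)^2$. Apply Cauchy--Schwarz along a simple path in the Schreier graph of $S$ on $\Omega$. By (\ref{eq:defect}), we obtain
\begin{equation}\label{eq:const}
|F_\theta(x)-F_\theta(x')|\leq M^{-1/2}\qquad\text{for all $x,x'\in\Omega$.}
\end{equation}

By Lemma \ref{lem:twin}, some $x_0$ has $F_\theta(x_0)\geq n^{-18\delta}$ at $\theta=M^{-1/4}$. The function $F_\theta(x_0)$ is non-decreasing in $\theta$, and there are $\gg\log n$ scales $10^jM^{-1/4}\leq M^{-1/8}$. As $\delta$ is small, one of these scales $\theta$ satisfies $F_{10\theta}(x_0)\leq1.01F$, where $F=F_\theta(x_0)$. Note that $\theta$ and $M^{-1/2}$ are $o(F)$.

No two points satisfy $4\theta<d(x,y)\leq8\theta$. Otherwise the balls of radius $2\theta$ about $x$ and $y$ would be disjoint, and both would lie in the ball of radius $10\theta$ about $x$. With (\ref{eq:const}), this would give
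\[F_{10\theta}(x)^2\geq F_\theta(x)^2+(F_\theta(y)-8\theta)^2=(2-o(1))F^2,\]
whereas $F_{10\theta}(x)\leq(1.01+o(1))F$.

Hence $d(x,y)\leq4\theta$ is an equivalence relation. It is invariant under $S$, because $e_s\leq\theta$ by (\ref{eq:defect}). It is not equality, because $F>0$ and $\psi_{p_0}$ vanishes on the diagonal. Since $\langle S\rangle$ is primitive, there is only one class.

Thus all rows of $\psi_{p_1}$ are within $o(1)$ of a single non-negative function $\phi$. The columns have norm $1+o(1)$, so $\|\phi-1\|=o(1)$. It follows that $\|\psi_{p_1}-1\|=o(1)$, and so $\nu_{p_1}$ is within $o(1)$ of uniform in total variation. This proves Proposition \ref{prop:mix}.\qed

\section{Wielandt's lemma revisited}\label{sec:wiel}

Wielandt showed that a permutation group with a large alternating section has an element of small support \cite[Thm.~5.5A]{DM}. We need many such elements, all of them short.

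\begin{prop}\label{prop:supp}
There is a subgroup $K\leq\Sym(\Omega)$ that moves at most $n/100$ points and satisfies $f(K)\geq10\kappa$.
\end{prop}

\subsection{Marked subgroups}
A {\em mark} of $K\leq\Sym(\Omega)$ is a family $\mathcal P$ of disjoint $K$-invariant sets, called blocks, on each of which $K$ acts by even permutations. It gives a restriction homomorphism
\[\pi:K\to\Sigma(\mathcal P)=\prod_{W\in\mathcal P}\Alt(W).\]
We say $(K,\mathcal P)$ is {\em $\rho$-full} if $\pi(A^\rho\cap K)=\Sigma(\mathcal P)$. Put $r'=\lfloor n^{1+3\epsilon/4}\rfloor$. A point $z$ is {\em attached} if $(K_z,\mathcal P)$ is not $r'$-full.

For a refinement $\mathcal Q$ of $\mathcal P$, put
\[K[\mathcal Q]=\pi^{-1}(\Sigma(\mathcal Q)),\qquad\iota(\mathcal Q)=\log[\Sigma(\mathcal P):\Sigma(\mathcal Q)].\]
We say $(K,\mathcal P)$ is {\em stable} if $f(K)-f(K[\mathcal Q])\geq(1-\eta)\iota(\mathcal Q)$ for every $\mathcal Q$. This condition is akin to globalness in \cite{KL}. It is preserved when blocks are deleted from $\mathcal P$.

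\begin{lem}\label{lem:full}
Let $(K,\mathcal P)$ be stable, with $b$ blocks of total size $\leq k$, each larger than a suitable absolute constant. Then $(K,\mathcal P)$ is $112b^2k^{1+3\eta}$-full.
\end{lem}
\begin{proof}
Order the blocks by non-decreasing size. Let $W$ be a block, of size $w$. By stability and Lemma \ref{lem:cos}(a), every $T\subset W$ has at least $\frac12\binom w{|T|}^{1-\eta}$ images under $A_K$. Hence $\langle A^2\cap K\rangle$ is transitive on $W$. It is also primitive, since a block of imprimitivity has at most $w$ images. In the same way, every ordered triple in $W$ has at least $(w(w-1)(w-2))^{1-\eta}$ images.

Let $W'$ be an earlier block, or the empty set. Refining $W$ and $W'$ into points, we find at least $(w!/2)^{1-2\eta}$ elements of $A_K$ that agree on $W'$ and are distinct on $W$. Let $\Theta$ be the set of their restrictions to $W$.

We now use Bochert's argument. By pigeonhole, every subset of $W$ of size $\lfloor w/3\rfloor$ contains the support of a non-trivial element of $\Theta\Theta^{-1}$. Choose $T_1\subset W$, and then $T_2\subset W\setminus T_1$, each maximal subject to containing no such support. Take $x\in W\setminus(T_1\cup T_2)$. For $i=1,2$, some element of $\Theta\Theta^{-1}$ is supported in $T_i\cup\{x\}$ and moves $x$. By (F2), some element of $A^{16}\cap K$ is trivial on $W'$ and a $3$-cycle on $W$.

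By (F3), the Schreier graph of $A^2\cap K$ on ordered triples in $W$ is connected. By (F1), its diameter is at most $3k^{3\eta}$. Conjugating, we see that every $3$-cycle of $W$ is induced by an element of $K$ of length $\leq28k^{3\eta}$ that is trivial on $W'$.

Every $3$-cycle is a commutator of two $3$-cycles. A balanced tree of commutators, as in \cite[Lemma 5.4]{BS}, therefore gives elements that are trivial on all earlier blocks at once. This multiplies the length by at most $4b^2$. Finally, we obtain any element of $\Sigma(\mathcal P)$ by treating the blocks in order, using at most $k$ three-cycles in all.
\end{proof}

The next lemma lets us fix all unattached points. Although there may be $n$ of them, the loss $\kappa$ is incurred only once.

\begin{lem}\label{lem:close}
Suppose that $\pi(A^{r'}\cap K)$ has density $\geq e^{-\Delta}$ in $\Sigma(\mathcal P)$, and let $s\geq1$. Then there are $K'\leq K$ and a refinement $\mathcal Q$ of $\mathcal P$, with
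\[\iota(\mathcal Q)\leq(\Delta+\kappa)/\eta,\]
such that the following holds. If $\mathcal P'$ consists of the blocks of $\mathcal Q$ of size $\geq s$, then $(K',\mathcal P')$ is stable, and every point moved by $K'$ is attached.
\end{lem}
\begin{proof}
We alternate two operations on the current pair $(K,\mathcal P)$, starting with the first.
\begin{enumerate}
\item Choose $\mathcal Q$ to maximize $f(K[\mathcal Q])+(1-\eta)\iota(\mathcal Q)$. Pass to $(K[\mathcal Q],\mathcal Q)$, and delete the blocks of size $<s$. The new pair is stable, and $f$ has dropped by at most $(1-\eta)\iota(\mathcal Q)$.
\item If $K$ moves an unattached point $z$, pass to $K_z$. Otherwise stop.
\end{enumerate}
We stop after at most $n+1$ rounds. Apply Lemma \ref{lem:cos}(b) to the resulting chain of subgroups; this is allowed since $(n+1)(r'+2)\leq R-3$.

In operation (2), elements of length $\leq2$ meet at least $e^{f(K)-f(K_z)}$ cosets. In operation (1), elements of length $\leq r'$ meet all $e^{\iota(\mathcal Q)}$ cosets, because the point just fixed was unattached. The one exception is the first round, where they meet at least $e^{\iota(\mathcal Q)-\Delta}$ cosets. Comparing with the total drop in $f$, we get $\eta\sum\iota-\Delta\leq\kappa$, where the sum runs over all operations of type (1). The final blocks and the deleted blocks together form a refinement of the original mark with logarithmic index $\sum\iota$.
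\end{proof}

We need two bounds on the number of points lost. If $u\geq1$ points of a block of size $w$ end up in parts of size $<s$, that block contributes a factor of at least $w!/(2(w-u)!\,s^u)\geq(w/6s)^u$ to the index. Hence, if all blocks of $\mathcal P$ have size $\geq\Lambda s$, with $\Lambda>6$, then
\begin{equation}\label{eq:loss1}
\Bigl|\bigcup\mathcal P\setminus\bigcup\mathcal P'\Bigr|\leq\iota(\mathcal Q)/\log(\Lambda/6).
\end{equation}
Next, if $\mathcal P=\{V\}$ and $\iota(\mathcal Q)<|V|/5$, then
\begin{equation}\label{eq:loss2}
\text{some block of $\mathcal Q$ contains all but at most $2\iota(\mathcal Q)$ points of $V$.}
\end{equation}
Indeed, a union of blocks of size $j\leq|V|/2$ forces $e^{\iota(\mathcal Q)}\geq\binom{|V|}j\geq2^j$. If no block had size $\geq|V|/2$, we could take $j\geq|V|/3$, which is impossible. So we may take the complement of the largest block.

\subsection{Existence of a mark}
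The following lemma combines Babai's splitting argument \cite{Bab} with Pyber's passage to a setwise stabilizer \cite{Pyb}, as in \cite[\S5.1]{Hel18}.

\begin{lem}\label{lem:mark}
Let $n^{-1/2}\leq\beta\leq e^{-\eta/100}$ and $\ell=\lceil3\log n/\log(1/\beta)\rceil$. Suppose that $\delta\ell\leq1/4$. Then there are a set $V$ of size $k=\lfloor h/(2\ell\log n)\rfloor$ and a subgroup $K$ with mark $\{V\}$ such that $\pi(A^{r'}\cap K)$ has density $\geq\beta^k$ in $\Alt(V)$.
\end{lem}
\begin{proof}
Choose points $x_1,x_2,\dots$ for as long as possible, subject to $x_i$ having more than $\beta n$ images under $(A^4)_{(x_1,\dots,x_{i-1})}$. Let $U$ be the set of all the points chosen. The pairs $(x,x^g)\in\Omega^{(2)}$ with $g\in(A^4)_{(U)}$ form a set $E$ of density $\leq\beta$. Since $N(\beta+n^{-6})^\ell<1$, Proposition \ref{prop:mix} gives $c_1,\dots,c_\ell\in A^{R/10}$ such that no pair is sent into $E$ by every $c_j$.

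Apply Lemma \ref{lem:col} to each $c_j$, with $A'=A$. If $x^a\neq x^{a'}$ and $a,a'$ have the same $j$th colour, then $(x^a,x^{a'})^{c_j}\in E$. So the $\ell$ colours determine an element of $A$. Hence $h\leq\ell(\log2+\kappa+|U|\log n)$, and so $|U|\geq k$.

Let $V=\{x_1,\dots,x_k\}$, and let $K$ be the largest subgroup with mark $\{V\}$. Its index is at most $2n^k/k!$. The tuple $(x_1,\dots,x_k)$ has at least $(\beta n)^k$ images under $A^{4k}$. One coset of $K$ accounts for at least $\beta^kk!/2$ of them, so $|\pi(A^{8k}\cap K)|\geq\beta^kk!/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:supp} in the large case}
Put
\[I=\lceil1201/\alpha\rceil,\quad q=\lceil24/\alpha\rceil,\quad\gamma=\frac{\alpha}{10(I+1)},\quad\Lambda=n^\gamma,\quad r=\lfloor n^{1+\epsilon/2}\rfloor.\]
Apply Lemma \ref{lem:mark} with $\beta=n^{-\eta\gamma/10}$. Then $\ell\ll1$ and $k\asymp h/\log n$. For $0\leq i\leq I$, put $s_i=k(2q\Lambda)^{-i-1}$, so that $s_i\geq n^{3\alpha/4}$.

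We construct stable pairs $(K_i,\mathcal P_i)$, with $K_0\geq K_1\geq\cdots$, such that every point moved by $K_i$ is attached. The blocks of $\mathcal P_i$ will have size $\geq s_i$, and total size between $k/(2(4q)^i)$ and $k$. There are then $O(n^{\alpha/10})$ blocks, so each pair is $r$-full by Lemma \ref{lem:full}.

We get $(K_0,\mathcal P_0)$ from Lemma \ref{lem:close}, with $s=s_0$ and $\Delta=k\log(1/\beta)$. By (\ref{eq:loss1}), at most $k/5+O(\delta k)$ points are lost.

Suppose we have $(K,\mathcal P)=(K_i,\mathcal P_i)$, with $i<I$. Write $\Sigma=\Sigma(\mathcal P)$. Then $\log|\Sigma|\gg h$, so $f(K)\geq\log|\Sigma|-\kappa\geq10\kappa$ by Lemma \ref{lem:cos}(b). If $K$ moves at most $n/100$ points, we are done. Assume that it moves more. Write $B(\rho)=A^\rho\cap K$, and choose a preimage $\tilde\sigma\in B(r)$ of each $\sigma\in\Sigma$.

{\em Step 1. If $z$ is attached and $\rho\leq25Ir$, then}
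\begin{equation}\label{eq:gap}
|z^{B(\rho)\cap\ker\pi}|\leq n^{-\alpha/6}\,|z^{B(\rho+r)}|.
\end{equation}
Let $\Theta=\pi(B(2\rho+2r)_z)$. Since $z$ is attached and $6\rho+6r\leq r'$, we have $\Theta^3\neq\Sigma$. By (F4), $|\Theta|\leq n^{-\alpha/6}|\Sigma|$. Consider the map $(y,\sigma)\mapsto y^{\tilde\sigma}$ from $z^{B(\rho)\cap\ker\pi}\times\Sigma$ to $z^{B(\rho+r)}$. If $(y,\sigma)$ and $(y',\sigma')$ have the same image, then $\sigma\sigma'^{-1}\in\Theta$. So its fibres have size at most $|\Theta|$, and (\ref{eq:gap}) follows.

Split each block $W$ into $q$ parts $W_1,\dots,W_q$, as equally as possible. Put $\Sigma_j=\prod_W\Alt(W_j)\leq\Sigma$.

{\em Step 2. For each $z$, we have $\Sigma_j\subset\pi(B(24r)_z)$ for at least half of the indices $j$.}

There is a set $\Phi\subset\Sigma_1\times\dots\times\Sigma_q$ of density $\geq1/n$ on which $z^{\tilde\sigma}$ is constant. Then $\Phi\Phi^{-1}\subset\pi(B(2r)_z)$. Let $d_j$ be the largest density in $\Sigma_j$ of the set of $j$th coordinates of those elements of $\Phi$ that have prescribed earlier coordinates. As $\prod d_j\geq1/n$, we have $d_j>n^{-\alpha/6}$ for all but $6/\alpha$ indices. For these $j$, (F4) shows that $(\Phi\Phi^{-1})^3$ contains elements with arbitrary $j$th coordinate and trivial earlier coordinates. The same argument applies with ``later'' in place of ``earlier''. Taking commutators and using (F4) again, we get $\Sigma_j\subset(\Phi\Phi^{-1})^{12}$ for all but $12/\alpha\leq q/2$ indices.

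{\em Step 3. The next pair.} Choose $j$ so that the inclusion in Step 2 holds for at least $n/200$ of the points $z$ moved by $K$. The group $K^*=\pi^{-1}(\Sigma_j)$, marked by the sets $W_j$, is $r$-full. Its blocks have size $\geq s_i/(2q)=\Lambda s_{i+1}$. Apply Lemma \ref{lem:close} to it, with $\Delta=0$ and $s=s_{i+1}$, to obtain $(K_{i+1},\mathcal P_{i+1})$. By (\ref{eq:loss1}), only $O(\delta k)$ points are lost. For small $\delta$, the total size of the blocks is therefore as required.

Let $z$ be one of those $n/200$ points, and let $g\in A^\rho\cap K^*$, where $\rho\leq25(I-1)r$. Choose $g_0\in B(24r)_z$ with $\pi(g_0)=\pi(g)$. Then $z^g=z^{g_0^{-1}g}$, and $g_0^{-1}g\in B(\rho+24r)\cap\ker\pi$. By (\ref{eq:gap}),
\[|z^{A^\rho\cap K_{i+1}}|\leq n^{-\alpha/6}\,|z^{A^{\rho+25r}\cap K_i}|.\]
For all other points, the same inequality holds without the factor $n^{-\alpha/6}$. Hence the quantity
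\[\Psi_i=\sum_{z\in\Omega}\log\bigl|z^{A^{25r(I-i)}\cap K_i}\bigr|\in[0,n\log n]\]
satisfies $\Psi_{i+1}\leq\Psi_i-(\alpha/1200)\,n\log n$. This cannot happen $I$ times, so some $K_i$ moves at most $n/100$ points.\qed

\subsection{Proof of Proposition \ref{prop:supp} in the small case}
The argument above would now need too many rounds. On the other hand, we can afford to multiply lengths by powers of $h$. This lets us work with the groups that short elements generate. Apply Lemma \ref{lem:mark} with $\beta=e^{-\eta/100}$. Then
\[k\asymp h/(\log n)^2,\qquad\kappa\asymp k/(\log n)^4.\]

Put $r_0=\lfloor h^2\rfloor$. Call $(K,V)$ {\em closed} if the following conditions hold:
\begin{itemize}
\item $(\log n)^2\leq|V|\leq k$, and $(K,\{V\})$ is $r_0$-full;
\item $K$ is generated by $A^{r_0}\cap K$;
\item $\pi(K_z)\neq\Alt(V)$ for every point $z$ moved by $K$.
\end{itemize}
For a closed pair and $z\in\Omega$, let $J_K(z)\subset V$ be the set given by (F5) for $\pi(K_z)$. It is the complement of the long orbit of $K_z$ on $V$. It has at most $\log n$ points, it is non-empty when $K$ moves $z$, and $J_K(z^g)=J_K(z)^g$ for $g\in K$.

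\begin{lem}\label{lem:closed}
Let $\{V\}$ be a mark of $K$, with $2(\log n)^2\leq|V|\leq k$. Suppose that $\pi(A^{r'}\cap K)$ has density $\geq e^{-\Delta}$, where $\Delta+\kappa\leq\eta|V|/10$. Then there is a closed pair $(K',V')$ with $K'\leq K$, $V'\subset V$ and $|V\setminus V'|\leq2(\Delta+\kappa)/\eta$.
\end{lem}
\begin{proof}
Lemma \ref{lem:close} with $s=|V|/2$, together with (\ref{eq:loss2}), gives a stable pair $(\tilde K,\{V'\})$ with $V'$ of the required size. It is $r_0$-full by Lemma \ref{lem:full}. Let $K'=\langle A^{r_0}\cap\tilde K\rangle$.

Suppose that $K'$ moves $z$ and that $\pi(K'_z)=\Alt(V')$. Then $K'$ is transitive on $z^{K'}\times\Alt(V')$. By (F1), the Schreier graph of $A^{r_0}\cap K'$ on this set has diameter $\leq3n$. So $(K'_z,\{V'\})$ is $3nr_0$-full. Since $3nr_0\leq r'$, this contradicts the fact that $z$ is attached for $\tilde K$.
\end{proof}

Lemmas \ref{lem:mark} and \ref{lem:closed} give a closed pair with $|V|\geq0.9k$. Among all closed pairs, fix $(K,V)$ minimizing $f(K)-(4h/k)|V|$. As $0\leq f\leq h$, we have $|V|\geq k/2$. Moreover, every closed pair $(K',V')$ with $V'\subset V$ satisfies
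\begin{equation}\label{eq:min}
f(K)-f(K')\leq(4h/k)\,|V\setminus V'|\ll(\log n)^2\,|V\setminus V'|.
\end{equation}

\begin{lem}\label{lem:fibre}
Let $z\in\Omega$, $L=K_{(J_K(z))}$ and $O=z^L$. Then $A^{r_0}\cap L$ induces at most $\exp(O(k/\log n))$ permutations of $O$.
\end{lem}
\begin{proof}
Let $U=V\setminus J_K(z)$. The pair $(L,\{U\})$ is $r_0$-full. By (F5), $L_z$ maps onto $\Alt(U)$, so $L$ is transitive on $O\times U$. By Schreier's lemma, $L$ is generated by elements of length $\leq3r_0$. Lemmas \ref{lem:gen} and \ref{lem:heat} show that a lazy walk of $O(h(nh)^2)$ steps gives a random $g\in L$ with
\begin{equation}\label{eq:unif}
\Prob(\xi^g=\xi')\leq\frac2{|O||U|}\qquad\text{for all $\xi,\xi'\in O\times U$.}
\end{equation}
The length of $g$ is $O(n^2h^5)\leq R/10$.

Lemma \ref{lem:closed} gives a closed pair $(L',U')$ with $L'\leq L$, $U'\subset U$ and $|V\setminus U'|\ll\kappa$. By (\ref{eq:min}), $f(L)-f(L')\ll\kappa(\log n)^2$. Put $j=\lceil17\log n\rceil$. For any possible values $g_1,\dots,g_j$ of $g$, Lemma \ref{lem:cos}(c),(d) shows that $L^*=\bigcap_iL'^{g_i}$ satisfies
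\begin{equation}\label{eq:inter}
f(L)-f(L^*)\ll\kappa(\log n)^3\ll k/\log n.
\end{equation}
By Lemma \ref{lem:cos}(b), $A^{r_0}\cap L$ therefore meets at most $\exp(O(k/\log n))$ cosets of $L^*$.

Suppose first that $L'$ moves at most $|O|/4$ points of $O$. By (\ref{eq:unif}), a given point of $O$ is moved by $L'^g$ with probability $\leq1/2$. So we can choose the $g_i$ so that $L^*$ fixes $O$ pointwise, and the lemma follows.

Suppose instead that $L'$ moves more than $|O|/4$ points of $O$. We derive a contradiction. The set
\[E=\{(y,v):y\in O,\ v\in J_{L'}(y)\}\]
satisfies $|O|/4\leq|E|\leq|O|\log n$. It is $L'$-invariant, so each $v\in U'$ lies in exactly $|E|/|U'|$ of its pairs. By (\ref{eq:unif}), the expected intersection of $E^g$ with a set of size $\leq j|E|$ is at most $2j|E|(\log n)/|U|\leq|E|/2$. We can thus choose the $g_i$ one at a time so that $\bigl|\bigcup_iE^{g_i}\bigr|\geq j|E|/2$.

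By the bound on cosets after (\ref{eq:inter}), $\pi(A^{2r_0}\cap L^*)$ has density $e^{-o(k)}$ in $\Alt(U)$. Lemma \ref{lem:closed} gives a closed pair $(L'',U'')$ with $L''\leq L^*$ and $|U\setminus U''|=o(k)$. At least $j|E|/4$ of the pairs $(y,v)\in\bigcup_iE^{g_i}$ then have $v\in U''$. For each of them, the orbit of $v$ under $L''_y$ has at most $\log n$ points, because $L''\leq L'^{g_i}$. Hence $v\in J_{L''}(y)$. It follows that $j|O|/16\leq|O|\log n$, which is false.
\end{proof}

By a random choice, there is a set $V_1\subset V$ of size $\lfloor|V|/(100\log n)\rfloor$ that meets $J_K(z)$ for at most $n/100$ points $z$. Apply Lemma \ref{lem:closed} to $\pi^{-1}(\Alt(V_1))$, with mark $\{V_1\}$ and $\Delta=0$. We obtain a closed pair $(K_1,V_1')$ with $|V_1'|\gg k/\log n$. In particular, $f(K_1)\geq\log|\Alt(V_1')|-\kappa\geq10\kappa$.

It remains to show that $K_1$ fixes every $z$ with $J_K(z)\cap V_1=\emptyset$. For such a $z$ we have $K_1\leq L$, in the notation of Lemma \ref{lem:fibre}. Suppose that $K_1$ moves $z$. The kernel of the action of $K_1$ on $O$ lies in $(K_1)_z$. Its image in $\Alt(V_1')$ is then a proper normal subgroup, and so is trivial. Hence $A^{r_0}\cap K_1$ induces at least $|\Alt(V_1')|$ permutations of $O$. Since
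\[\log|\Alt(V_1')|\gg\frac{k\log\log n}{\log n},\]
this contradicts Lemma \ref{lem:fibre}.\qed

\section{Main argument}\label{sec:main}

\subsection{Short elements in general position}
We now move a subgroup by the random element of Proposition \ref{prop:mix}. The resulting elements still lie in $A^2$.

\begin{lem}\label{lem:spread}
Let $K$ move at most $n/100$ points, have all its orbits of size $\leq w$, and satisfy $f(K)\geq10\kappa$. Then there are a point $x$ and a random $g\in A^2$, always moving $x$, such that for every $y\neq x$
\[\Prob(y\in\supp g)\leq1/50,\qquad\Prob(x^g=y)\leq2w/n.\]
\end{lem}
\begin{proof}
Let $X$ be uniform on $A_K$. Give the point $i$ the weight $\Ent(i^X\mid1^X,\dots,(i-1)^X)$. The weights sum to $f(K)$, and the weight of a set $Z$ is at most $\Ent(X|_Z)$.

Let $c$ be as in Proposition \ref{prop:mix}. Let $Z_c$ be the set of $i$ such that all of $A^2\cap K^c$ fixes $i^c$. Then $f((K_{(Z_c)})^c)=f(K^c)$. By Lemma \ref{lem:cos}(b), $A_K^c$ meets at most $e^\kappa$ cosets of $(K_{(Z_c)})^c$. So $Z_c$ has weight at most $\kappa\leq f(K)/10$.

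By averaging, there are points $i$ and $x$ with $\Prob(i\in Z_c\mid i^c=x)\leq1/10$. Condition on the event that $i^c=x$ and $i\notin Z_c$, and choose $g\in A^2\cap K^c$ moving $x$. For $i'\neq i$ and $y\neq x$, the conditional probability that $i'^c=y$ is at most $2/n$. Summing over the points $i'$ moved by $K$ gives the first bound. Summing over the orbit of $i$ gives the second.
\end{proof}

\subsection{A short $3$-cycle}
Apply Lemma \ref{lem:spread} to the subgroup from Proposition \ref{prop:supp}. We shrink supports by commutators, as in \cite{BBS}.

Let $u$ move $x$, and let $s=|\supp u|$. By Markov's inequality, some value of $g$ fixes $x^u$ and moves at most $(s-1)/25$ points of $\supp u\setminus\{x\}$. Then $u'=ugu^{-1}g^{-1}$ sends $x$ to $x^{g^{-1}}\neq x$. By (F2), $u'$ is a $3$-cycle if $s\leq25$. Otherwise it moves at most $3+3s/25\leq s/4$ points.

Start with $u\in A^2$ and iterate. Each step takes a length $\ell$ to at most $2\ell+4$, and there are at most $\log_4n+1$ steps. We obtain a $3$-cycle of length $O(\sqrt n)$.

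\subsection{Filling the group}
Let $\Gamma_\rho$ be the graph on $\Omega$ in which two points are adjacent when they lie in the support of a $3$-cycle of length $\leq\rho$.

The graph $\Gamma_{3n}$ is connected. To see this, consider the partition of $\Omega$ generated by the supports of the conjugates of our $3$-cycle by $A^j$. If this partition is the same for $j$ and $j+1$, then it is invariant under $A$, and so has one class. This must happen for some $j<n$.

\begin{lem}\label{lem:path}
If three distinct points are at mutual distance $\leq d$ in $\Gamma_\rho$, then the $3$-cycles on them have length $O(d\rho)$.
\end{lem}
\begin{proof}
Let $\tau_1,\dots,\tau_j$ be the transpositions along a shortest path from $x$ to $y$. Then $(x\,y)=\tau_1\cdots\tau_j\cdots\tau_1$. So $(x\,y)(x\,z)$ is a product of an even number, at most $4d$, of transpositions along edges, in which consecutive ones share a point. The product of two consecutive ones is an even permutation of the union of the supports of two intersecting $3$-cycles of length $\leq\rho$. These two cycles generate the alternating group on that union, which has at most five points. The product therefore has length $O(\rho)$.
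\end{proof}

Let $w=\lfloor n^{\epsilon/2}\rfloor$. Take a walk of length $<2n$ through all vertices of $\Gamma_{3n}$, and list the vertices in order of first visit. From the start of the list, cut off $\lfloor n/(100w)\rfloor$ consecutive sets $U_i$ of size $w$. Their diameters in $\Gamma_{3n}$ sum to at most $2n$. By Lemma \ref{lem:path}, $K=\prod_i\Alt(U_i)$ lies in $A^{O(n^2w)}$. Since $\log|K|\gg n\log n$ and $\kappa\leq\delta n\log n$, Lemma \ref{lem:cos}(b) gives $f(K)\geq10\kappa$.

Apply Lemma \ref{lem:spread} to this $K$, obtaining new $x$ and $g$. Choose a $3$-cycle $(x\,y\,z)$ of length $\leq3n$. With probability $\geq24/25$, the element $g$ fixes $y$ and $z$, and so conjugates this cycle to $(x^g\,y\,z)$. On this event, $x^g$ takes at least $n/(3w)$ values. Thus $y$ has at least $n/(3w)$ neighbours in $\Gamma_{3n+4}$.

We can move $y$ to any point by a word of length $<n$. So $\Gamma_{6n}$ has minimum degree at least $n/(3w)$, and by (F1) its diameter is at most $9w$. By Lemma \ref{lem:path}, every $3$-cycle has length $O(nw)$. Therefore $\Alt(\Omega)\subset A^{O(n^2w)}\subset A^{R-1}$, and so $A^R=\langle A\rangle$. This completes the proof of Theorem \ref{thm:main}.\qed

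\section{Optimality of the exponent}

The example rests on the slow growth of inverted orbits, a mechanism used for infinite groups by Bartholdi and Erschler \cite{BE}.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $b$ be large, $m=\lceil b^{4/\epsilon-1}\rceil$ and $n=mb$, so that $b\sim n^{\epsilon/4}$. Arrange $\Omega$ in $m$ columns of height $b$. Let $H=\Sym(b)^m$ be the group preserving every column. Let $A$ consist of $H$, the $m-1$ swaps of neighbouring columns, and one transposition $\tau$ joining the first two columns. Then $A$ generates $\Sym(n)$, and $\log|A|\sim(\epsilon/4)\,n\log n$.

Consider a word of length $\rho\leq n^{2-\epsilon}$, and move all the column swaps in it to the right. We obtain a product of elements of $H$ and conjugates of $\tau$, followed by a permutation of the columns. Each conjugate of $\tau$ is supported on the two columns that the preceding swaps have brought to the first two positions.

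Each swap moves one column one step to the left. So, if $u$ different columns ever reach the first two positions, then $(u-1)(u-2)/2\leq\rho$. Thus $u\leq u_0=\lfloor\sqrt{2\rho}\rfloor+2$. Choosing these columns and the final permutation of the columns, we get
\[|A^\rho|\leq2^m\,m!\,(u_0b)!\,|H|\leq\exp\bigl(O(n^{1-\epsilon/4}\log n)\bigr)\,|A|\leq|A|^{1+n^{-\epsilon/5}}.\qedhere\]
\end{proof}

\end{document}
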